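\documentclass[11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\U}{\mathrm U}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\sW}{\mathsf W}
\newcommand{\sX}{\mathsf X}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Optimal Fourier and small ball exponents for word maps on unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
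Let $\tau$ be the measure on $\SU_n$ induced by a word of length $\ell\ge2$. Avni, Glazer and Larsen proved three estimates for $\tau$ whose exponents do not depend on $n$. We find the best exponent in each. A small ball $B$ satisfies $\tau(B)\le C\mu(B)^{1/(\ell+1)}$, where $\mu$ is Haar measure. The convolution power $\tau^{*t}$ has bounded density for $t\ge\ell+2$. The Fourier coefficient at a character $\rho$ of large degree is at most $\rho(1)^{1-2/\ell+o(1)}$. All three results hold in every rank, and all three are sharp for the word $x^\ell$ on $\SU_\ell$. The main step is a sharp bound on negative moments of the Weyl discriminant of a random word value, valid in every compact semisimple Lie group.
\end{abstract}
\maketitle

\section{Introduction}

Fix a word $w\ne1$ in the free group $F_r$. Given a compact group $K$ with Haar probability measure $\mu_K$, put $\sW=w(\sX_1,\dots,\sX_r)$, where the $\sX_i$ are independent with law $\mu_K$. Let $\tau_{w,K}$ be the law of $\sW$. Conjugate words have the same law, and a single letter has law $\mu_K$. We therefore assume throughout that $w$ is cyclically reduced, of length $\ell\ge2$.

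As in \cite{AGL}, we give $\SU_n$ the bi-invariant Riemannian metric of diameter $1$ and write $B(g,\delta)$ for its balls. Avni, Glazer and Larsen \cite[Theorem 1.1]{AGL} proved that
\begin{equation}\label{eq:AGL}
\tau_{w,\SU_n}(B(g,\delta))\le\mu_{\SU_n}(B(g,\delta))^{\epsilon}
\end{equation}
for all $n$, all $g$ and all $\delta<\delta(w)$. Their exponent is $\epsilon=1/(256(\ell+1))$ when $n>8\ell$, and $\epsilon=1/(2\cdot10^4\ell^3)$ otherwise. Our main theorem gives the best exponent.

\begin{thm}\label{thm:ball}
\begin{enumerate}
\item There is $\delta(w)>0$ such that, for every $n\ge2$, $g\in\SU_n$ and $0<\delta<\delta(w)$,
\[
\tau_{w,\SU_n}(B(g,\delta))\le C_\ell\,\mu_{\SU_n}(B(g,\delta))^{1/(\ell+1)}.
\]
The constant $C_\ell$ can be omitted unless $n=\ell$ and $w=x_i^{\pm\ell}$.
\item There is an absolute constant $C$ such that, for every $n\ge2$, $g\in\SU_n$ and $0<\delta<1/3$,
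\[
\tau_{w,\SU_n}(B(g,\delta))\le C^{n^2}\delta^{n^2/\ell-3n}.
\]
\end{enumerate}
\end{thm}

Thus \eqref{eq:AGL} holds in all ranks with any $\epsilon<1/(\ell+1)$, and in large rank with any $\epsilon<1/\ell$.

By \cite[Theorem 1.4]{AGL}, the density of $\tau_{w,\SU_n}^{*t}$ is bounded for $t>5120\ell^3$, and for $t>3072\ell$ when $n>8\ell$. We determine how many convolutions are needed.

\begin{thm}\label{thm:density}
The measure $\tau_{w,\SU_n}^{*t}$ has a continuous density for every $n\ge2$ and every $t\ge\ell+2$. If $n>\ell$, then $t\ge\ell+1$ suffices.
\end{thm}

The third result concerns Fourier coefficients. In \cite[Theorems 1.7 and 4.8]{AGL}, the bound $|\E\rho(\sW)|\le\rho(1)^{1-\theta}$ is proved for characters of high degree, with $\theta=2^{-10}/\ell$ in large rank.

\begin{thm}\label{thm:fourier}
For every $\theta<2/\ell$ there is $C=C(w,\theta)$ such that $\E|\rho(\sW)|\le\rho(1)^{1-\theta}$ for every $n\ge2$ and every $\rho\in\Irr(\SU_n)$ with $\rho(1)\ge2^{Cn^2\log n}$.
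\end{thm}

The same then holds for $\U_n$, since scalars do not affect $|\rho(\sW)|$.

\begin{rem}
The numbers $1/(\ell+1)$, $1/\ell$, $\ell+2$, $\ell+1$ and $2/\ell$ above are all best possible, for every $\ell\ge2$. See Proposition \ref{prop:optimal}.
\end{rem}

These theorems rest on estimates for the \emph{Weyl discriminant}. This is the class function $D$ given on a maximal torus by $\prod_\alpha(1-\alpha)$, the product being over all roots. If $g\in\U_n$ has eigenvalues $g_1,\dots,g_n$, then $D(g)=\prod_{i\ne j}|g_i-g_j|$. We also use the regularization
\[
D_\delta(g)=\prod_{i,j=1}^n|1-(1-\delta)g_i\bar g_j|\qquad(0<\delta\le1/2).
\]

\begin{thm}\label{thm:disc}
\begin{enumerate}
\item In every compact connected semisimple Lie group, $\E D(\sW)^{-s}<\infty$ for all $0<s<1/\ell$.
\item In $\SU_n$ we have $\E D_\delta(\sW)^{-1/\ell}\le16^{n^2}\delta^{-3n}$ for all $n\ge2$ and $0<\delta\le1/2$.
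\end{enumerate}
\end{thm}

\begin{cor}\label{cor:general}
Let $K$ be a compact connected simple Lie group with Coxeter number $h$. For $0<\theta<2/\ell$ we have $\E|\rho(\sW)|\le C(K,w,\theta)\rho(1)^{1-\theta}$ for all $\rho\in\Irr(K)$. The measure $\tau_{w,K}^{*t}$ has a continuous density for all $t>\ell(1+1/h)$.
\end{cor}

\subsection{Methods and ideas of proof}

Part (2) of Theorem \ref{thm:disc} handles large rank. We use the trajectory method of \cite[\S4]{AGL}, which goes back to \cite{LS}. In place of many short trajectories we follow a single one, of length almost $n$. This bounds a negative moment of the Gram determinant of $v,\sW v,\sW^2v,\dots$. Averaging over $v$, and using the positivity of logarithmic energy, turns that determinant into the discriminant.

Trajectories say nothing when $n\le\ell$, and this range contains the extremal example. For part (1) we put the most frequent letter of $w$ in a maximal torus and view $D(\sW)$ as a regular function of the remaining letters. Each of these occurs at most $\ell/2$ times. We show that negative moments of a regular function on a semisimple group are controlled by its highest weight component. For $D(\sW)$ that component is an explicit product, and what remains is an integral over the torus. For $n\le\ell$ we apply the same argument to a second class function, which vanishes to order at least $n^2-1$ at the identity.

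\subsection{Related work and further discussion}

Avni and Glazer \cite{AG} conjectured a bound $|\E\rho(\sW)|\le\rho(1)^{1-\theta(w)}$ for all characters and all ranks. It was recently proved by Avni, Glazer, Keevash and Lifshitz \cite{AGKL}, with $\theta(w)$ of order $\ell^{-2}$ in large rank. They deduce that the $L^\infty$-mixing time is $O(\ell^2)$ in large rank, and they raise the question whether it is linear.

We do not settle that question. Our bounds lose a factor of at least $C^{n^2}$, so they give no information on balls of large radius or on characters of small degree. The open range of radii is $\delta\ge\delta(w)$.

Singularities of word maps were studied through degenerations by Glazer and Hendel \cite{GH}, and log canonical thresholds give the low rank bounds in \cite[\S5]{AGL}. Our Lemma \ref{lem:BS} is a known fact about Schubert divisors; compare \cite{Knu,Smi}. The proofs in \S\ref{sec:char} refine those of \cite[\S3]{AGL}. The power of $\rho(1)$ in Lemma \ref{lem:center} is that of Hare's character bound \cite{Har}. The point there is the dependence on $g$.

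\section{Preliminaries}

\subsection{Semisimple groups}

Let $K$ be compact, simply connected and semisimple, with complexification $G$. Let $T\subset G$ be the complexification of a maximal torus of $K$. Let $\Phi$ be the root system, $\alpha_i$ the simple roots, $\varpi_i$ the fundamental weights, and $\varpi=\sum\varpi_i$. Let $U$ be the unipotent subgroup of the positive roots, and let $\omega$ represent the longest element of the Weyl group. Let $\xi:\C^\times\to T$ be the sum of the positive coroots, and put $|\lambda|=\langle\lambda,\xi\rangle$. Then $\omega\xi(R)\omega^{-1}=\xi(R)^{-1}$.

For a dominant weight $\lambda$, let $\pi_\lambda$ be the irreducible representation, $\chi_\lambda$ its character, and $M_\lambda\subset\C[G]$ its space of matrix coefficients. Let $E_\lambda$ be the $T$-equivariant projection onto the highest weight line. Define $\Delta_\lambda$ by $E_\lambda\pi_\lambda(g)E_\lambda=\Delta_\lambda(g)E_\lambda$. Then $\Delta_{\lambda+\nu}=\Delta_\lambda\Delta_\nu$, and
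\begin{equation}\label{eq:limit}
R^{-|\lambda|}\pi_\lambda(\xi(R))\longrightarrow E_\lambda\qquad(R\to\infty).
\end{equation}
The finite dimensional spaces
\[
\cF_\lambda=M_\lambda\oplus\bigoplus_{|\nu|<|\lambda|}M_\nu
\]
satisfy $\cF_\lambda\cF_\nu\subset\cF_{\lambda+\nu}$. Inversion maps $\cF_\lambda$ to $\cF_{\lambda^*}$, where $\lambda^*$ is the dual weight, and $\varpi^*=\varpi$. For $F\in\cF_\lambda$ put
\[
\widehat F(h,h')=\lim_{R\to\infty}R^{-|\lambda|}F(h\xi(R)h').
\]
This depends linearly on $F$ and lies in a finite dimensional space of regular functions on $G\times G$. We write $\|\cdot\|$ for a fixed norm on any such space.

A class function has \emph{leading weight} $\lambda$ if it lies in $\cF_\lambda$ and $\chi_\lambda$ occurs in it. Leading weights add under multiplication. The discriminant $D$ has leading weight $2\varpi$ and is non-negative on $K$.

\subsection{Integrability}

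We use the following semicontinuity theorem.

\begin{thm}[{Demailly--Koll\'ar \cite[Theorem 0.2(2)]{DK}}]\label{thm:DK}
Let $\phi_j\to\phi$ in $L^1_{\mathrm{loc}}$, where all functions are plurisubharmonic on $\C^N$. Suppose that $e^{-2c\phi}$ is locally integrable for some $c>1$. Then $e^{-2\phi_j}\to e^{-2\phi}$ in $L^1$ on every compact set.
\end{thm}

The passage from complex to real integrals is standard.

\begin{lem}\label{lem:real}
Let $Z$ be a smooth irreducible real variety with $Z(\R)$ compact, and let $P,F$ be non-zero regular functions defined over $\R$. If $|P|^2|F|^{-2s}$ is locally integrable on $Z(\C)$, then $|P||F|^{-s}$ is integrable on $Z(\R)$.
\end{lem}

\begin{proof}
Take a log resolution of $PF$ over $\R$. Near a real point of it, $P$, $F$ and the Jacobian are units times monomials $z^p,z^f,z^k$ in real coordinates. Complex integrability gives $k_j+p_j-sf_j>-1$ for all $j$. This is also the condition for real integrability.
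\end{proof}

\subsection{Unitary groups}

By \cite[Lemma 6.2 and Corollary 6.4]{AGL}, for $0<\delta<1$,
\begin{equation}\label{eq:vol}
\delta^{n^2-1}\le\mu_{\SU_n}(B(g,\delta))\le6^{n^2}\delta^{n^2-1},
\end{equation}
and $\|h-g\|_{\mathrm{HS}}\le\pi\sqrt n\,\delta$ for $h\in B(g,\delta)$. Also $ge^{A}\in B(g,\delta)$ if $A\in\mathfrak{su}_n$ has operator norm at most $\delta$. The factors of $D_\delta$ satisfy
\begin{equation}\label{eq:factor}
\max\bigl(\delta,|g_i-g_j|/\sqrt2\bigr)\le|1-(1-\delta)g_i\bar g_j|\le\min\bigl(2,\delta+|g_i-g_j|\bigr).
\end{equation}
Let $\osc(g)$ be the length of a shortest arc containing the eigenvalues of $g$. For fixed $n$ and $g\in\SU_n$, it is comparable both to the diameter of the spectrum and to the distance from $g$ to the center.

An irreducible character of $\U_n$ is given by integers $l_1>\dots>l_n$, with
\begin{equation}\label{eq:weyl}
\rho(g)=\frac{\det(g_k^{l_j})}{\prod_{j<k}(g_j-g_k)},\qquad\rho(1)=\prod_{i<j}\frac{l_i-l_j}{j-i}.
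\end{equation}

\section{Character bounds}\label{sec:char}

The first bound will be used in large rank.

\begin{lem}\label{lem:uniform}
There is an absolute constant $C$ with the following property. Let $n\ge2$, $\rho\in\Irr(\U_n)$, $0<\kappa\le1$ and $\delta=\frac12\rho(1)^{-2/(\kappa n)^2}$. Then, for all $g\in\U_n$,
\[
|\rho(g)|\le n^{Cn^2}\rho(1)^{2\kappa}D_\delta(g)^{-1/2}.
\]
\end{lem}

\begin{proof}
Join two eigenvalues if their distance is less than $\delta$, and call the connected components clusters. Each has diameter at most $n\delta$. If some cluster has $k\ge\kappa n$ elements, then \eqref{eq:factor} gives
\[
D_\delta(g)\le2^{n^2}(2n\delta)^{k^2}\le(2n)^{n^2}\rho(1)^{-2},
\]
and the claim follows from $|\rho(g)|\le\rho(1)$.

Otherwise, take the Laplace expansion of the determinant in \eqref{eq:weyl} along the clusters. It has at most $n!$ terms, indexed by partitions of $\{1,\dots,n\}$ into sets $Y_b$ whose sizes are those of the clusters. Up to sign, each term of $\rho(g)$ is a product of character values of the groups $\U_{|Y_b|}$, with parameters $(l_i)_{i\in Y_b}$, divided by the product of the differences of eigenvalues in distinct clusters. By \eqref{eq:factor}, the denominator has absolute value at least $2^{-n^2}D_\delta(g)^{1/2}$. The numerator is at most $\prod_b\prod_{i<j\in Y_b}(l_i-l_j)$.

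The metric $d(i,j)=\log(1+|l_i-l_j|)$ satisfies $d(i,j)\le\frac1n\sum_k(d(i,k)+d(j,k))$. Since $|Y_b|\le\kappa n$, we get
\[
\sum_b\sum_{i<j\in Y_b}d(i,j)\le2\kappa\sum_{i<j}d(i,j)\le2\kappa\log\bigl((2n)^{n^2}\rho(1)\bigr).\qedhere
\]
\end{proof}

The second bound will be used in small rank.

\begin{lem}\label{lem:center}
Let $0\le\theta\le1/(n-1)$. For all $\rho\in\Irr(\U_n)$ and all non-scalar $g\in\U_n$,
\[
|\rho(g)|\le C_n\,\rho(1)^{1-\theta}\osc(g)^{-\theta n(n-1)/2}.
\]
\end{lem}

\begin{proof}
Constants here depend on $n$. Put $\epsilon=\osc(g)$, so that $\epsilon\le2\pi(1-1/n)$. After multiplying $g$ by a scalar, its eigenvalues are $e^{i\epsilon b_j}$ with $0=b_1\le\dots\le b_n=1$. By Harish-Chandra's formula \cite{HC},
\[
I_n(a,b):=\int_{\U_n}e^{i\tr(\operatorname{diag}(a)k\operatorname{diag}(b)k^{-1})}\,dk
=\frac{c_n\det(e^{ia_jb_k})}{\prod_{j<k}(a_j-a_k)(b_j-b_k)}.
\]
This function is entire in $a$, and $|I_n(a,b)|\le\exp(n\max_j|\operatorname{Im}a_j|)$ for $b\in[0,1]^n$. With $a=\epsilon l$, formula \eqref{eq:weyl} gives $|\rho(g)|\le C\rho(1)|I_n(a,b)|$.

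Choose $k$ with $b_{k+1}-b_k\ge1/n$. Laplace expansion gives, for $a'\in\C^n$ with distinct entries,
\[
I_n(a',b)=c\sum_{|Y|=k}\pm\frac{I_k(a'_Y,b_{\le k})\,I_{n-k}(a'_{Y^c},b_{>k})}{\prod_{i\in Y,\,j\notin Y}(a'_i-a'_j)\prod_{p\le k<q}(b_p-b_q)}.
\]
Choose $R\in[1,n^2]$ at distance at least $1/2$ from all the numbers $|a_i-a_j|/|i-j|$. Put $a'=a+\zeta(1,2,\dots,n)$. On the circle $|\zeta|=R$ we have $|a'_i-a'_j|\ge c(1+|a_i-a_j|)$ for $i\neq j$, and the numerators are bounded. By the maximum principle in $\zeta$, there is $Y$ with $|Y|=k$ and
\[
|I_n(a,b)|\le Ce^{-S},\qquad S=\sum_{i\in Y,\,j\notin Y}d(i,j),\qquad d(i,j)=\log(1+|a_i-a_j|).
\]
Apply the triangle inequality through a fixed point outside $Y$. It shows that the pairs inside $Y$ contribute at most $(k-1)S$ to $\sum_{i<j}d(i,j)$. Likewise the pairs outside $Y$ contribute at most $(n-k-1)S$. Hence $S\ge\theta\sum_{i<j}d(i,j)$, and so $e^S\ge(\epsilon^{n(n-1)/2}\rho(1))^\theta$.
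\end{proof}

\section{Probability bounds in large rank}

In this section we prove Theorem \ref{thm:disc}(2). If $n\le\ell$, it follows from $D_\delta\ge\delta^{n^2}$. So assume $n>\ell$, and put $m=\lfloor(n-1)/\ell\rfloor$. For $g\in\U_n$ and a unit vector $v$, let $\Gamma(g,v)$ be the Gram determinant of $v,gv,\dots,g^{m-1}v$.

\begin{lem}\label{lem:gram}
For every unit vector $v$, we have $\E\,\Gamma(\sW,v)^{-\ell}\le2^{n^2}$.
\end{lem}

\begin{proof}
Apply the letters of the reduced word $w^{m-1}$ to $v$ one at a time. This gives vectors $v_0=v,v_1,\dots,v_{(m-1)\ell}$, with $v_{j\ell}=\sW^jv$. Let $Z_k$ be the span of $v_0,\dots,v_{k-1}$, and let $d_k=\dist(v_k,Z_k)$, so $d_0=1$. By induction on $k$, given $v_0,\dots,v_{k-1}$, the matrices $\sX_i$ are independent, and each is uniform among the elements of $\SU_n$ that agree with the steps already taken.

Let $A=\sX_i^{\pm1}$ be the matrix applied at step $k$. Let $V$ be the span of the vectors whose images under $A$ are prescribed by earlier steps. Since the word is reduced, $V\subset Z_{k-1}$. Also $AV\subset Z_k$. Write $v_{k-1}=p+q$ with $p\in V$ and $q\perp V$, so that $\|q\|\ge d_{k-1}$. Then $v_k=Ap+\|q\|\phi$, where $\phi$ is conditionally uniform on the unit sphere of $(AV)^\perp$; here we use $\dim V\le n-2$. Hence $d_k\ge d_{k-1}\beta_k$, where $\beta_k$ is the length of the projection of $\phi$ to $Z_k^\perp$.

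In particular, the $d_k$ are almost surely positive and $\dim Z_k^\perp=n-k$. Conditionally, $\beta_k^2$ has the beta distribution with parameters $(n-k,N-n+k)$, where $N=\dim(AV)^\perp\le n$. Therefore
\begin{equation}\label{eq:beta}
\E\bigl(\beta_k^{-2(n-k-1)}\bigm|v_0,\dots,v_{k-1}\bigr)=\binom{N-1}{n-k-1}\le2^n.
\end{equation}
On the other hand,
\[
\Gamma(\sW,v)\ge\prod_{j=1}^{m-1}d_{j\ell}^2\ge\prod_{k=1}^{(m-1)\ell}\beta_k^{2(m-\lceil k/\ell\rceil)}.
\]
Since $\beta_k\le1$ and $\ell(m-\lceil k/\ell\rceil)\le n-k-1$, the lemma follows by applying \eqref{eq:beta} repeatedly.
\end{proof}

\begin{lem}\label{lem:energy}
Let $g\in\U_n$, and let $v$ be a uniformly random unit vector. Then
\[
\E_v\,\Gamma(g,v)^{-\ell}\ge8^{-n^2}\delta^{3n}D_\delta(g)^{-1/\ell}.
\]
\end{lem}

\begin{proof}
Let $z_i$ be the coordinates of $v$ in an orthonormal eigenbasis of $g$. By the Cauchy--Binet formula,
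\begin{equation}\label{eq:CB}
\Gamma(g,v)=\sum_{|S|=m}\ \prod_{i\in S}|z_i|^2\prod_{\substack{i,j\in S\\ i\ne j}}|g_i-g_j|.
\end{equation}
The matrix
\[
k_{ij}=-\log|1-(1-\delta)g_i\bar g_j|=\operatorname{Re}\sum_{p\ge1}\frac{(1-\delta)^p}{p}g_i^p\bar g_j^{\,p}
\]
is positive semidefinite, and $k_{ij}\le k_{ii}=L:=\log(1/\delta)$. Put $u_i=\sum_jk_{ij}$ and $I=\sum_iu_i=-\log D_\delta(g)$. Positivity, applied to the vector $1_S-\frac1\ell(1,\dots,1)$, gives
\[
\sum_{i,j\in S}k_{ij}\ge\frac2\ell\sum_{i\in S}u_i-\frac I{\ell^2}.
\]
Put $c=\frac2\ell\max_iu_i\le2nL/\ell$ and $a_i=c-\frac2\ell u_i\ge0$. Consider the event that $|z_i|^2\le e^{-a_i}$ for all $i$. The vector $(|z_i|^2)$ is uniform on the simplex, and one of the $a_i$ is zero. So the event has probability at least
\[
n^{-n}e^{-\sum a_i}=n^{-n}e^{-cn+2I/\ell}.
\]
On this event, by \eqref{eq:factor}, each of the at most $2^n$ terms of \eqref{eq:CB} is at most $2^{m^2/2}\exp(mL+I/\ell^2-cm)$. Hence
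\[
\E_v\,\Gamma(g,v)^{-\ell}\ge n^{-n}2^{-n\ell-\ell m^2/2}\exp\bigl(I/\ell-\ell mL-c(n-\ell m)\bigr).
\]
It remains to use $\ell m\le n\le\ell m+\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disc}(2)]
Average Lemma \ref{lem:gram} over $v$, and apply Lemma \ref{lem:energy} with $g=\sW$.
\end{proof}

\section{Singularities of class functions of words}

We now prove Theorem \ref{thm:disc}(1). Passing to the simply connected cover does not change the law of $D(\sW)$, so we use the notation of \S2.1. Integrals over complex groups are taken with respect to Haar measure.

\subsection{Highest weight components}

\begin{lem}\label{lem:BS}
For $0<\sigma<1$, the function $|\Delta_\varpi(u\omega)|^{-2\sigma}$ is locally integrable on $U$.
\end{lem}

\begin{proof}
Let $e_i(z)$ be the simple root subgroups, and let $\dot s_i$ represent the simple reflections. Fix a reduced word $(i_1,\dots,i_N)$ for the longest element. We may take $\omega=\dot s_{i_1}\cdots\dot s_{i_N}$, as another choice multiplies the function by a constant. Then $z\mapsto\prod_je_{i_j}(z_j)\dot s_{i_j}$ is an isomorphism $\C^N\to U\omega$.

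Since $\langle\varpi,\alpha_i^\vee\rangle=1$, we have
\[
\Delta_\varpi(g\,e_i(z)\dot s_i)=c_iz\Delta_\varpi(g)+\Delta_\varpi(g\dot s_i)
\]
with $c_i\ne0$. Now integrate in $z_N,z_{N-1},\dots,z_1$, each time using
\[
\int_{|z|\le R}|az+b|^{-2\sigma}\le C_{R,\sigma}|a|^{-2\sigma}.\qedhere
\]
\end{proof}

The next proposition plays the role of the last inequality for functions on $G$.

\begin{prop}\label{prop:monic}
Let $\lambda=\sum\lambda_i\varpi_i$ be dominant. Let $0<s<s'$, with $s\lambda_i<1$ for all $i$. For every compact $\Omega\subset G$ there is $C$ such that
\[
\int_\Omega|F|^{-2s}\le C\|\widehat F\|^{-2s'}
\]
for all $F\in\cF_\lambda$ with $\|F\|\le1$.
\end{prop}

\begin{proof}
Define $\Psi:U^M\to G$ by $\Psi(u)=u_1\omega\cdots u_M\omega$. The groups $U$ and $\omega U\omega^{-1}$ generate $G$, so we can fix $M$ for which $\Psi$ is dominant. Then $\Psi$ is a submersion at some point. Hence there are a polydisc $B\subset U^M$, centered at $0$ in root coordinates, and a non-empty open set $O\subset G$, such that
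\begin{equation}\label{eq:push}
\int_Of\le C\int_Bf\circ\Psi\qquad\text{for all }f\ge0.
\end{equation}

\emph{Step 1: a grading.} Let $R>0$ act on $U^M$ by conjugating each entry by $\xi(R)$. The root coordinates have positive integer degrees, with sum $\Lambda=2M|\varpi|$. We have
\[
(\xi(R)u\xi(R)^{-1})\omega=\xi(R)\,u\omega\,\xi(R).
\]
It follows that $P_\nu(u)=\prod_j\Delta_\nu(u_j\omega)$ is homogeneous of degree $2M|\nu|$. By \eqref{eq:limit}, it also follows that
\[
P(u):=F(h\Psi(u)h')=A\,P_\lambda(u)+(\text{terms of lower degree}),\qquad A=\widehat F(h,h').
\]
Let $(h,h')$ range over a compact set. Then $A$ and the coefficients of $P$ are bounded.

\emph{Step 2: rescaling.} Choose $\eta>0$ with $\eta\Lambda\le s'-s$ and $s\lambda_i+\eta\le1$ for all $i$. The function
\[
\psi=\sum_i(1-\eta-s\lambda_i)\log|P_{\varpi_i}|
\]
is plurisubharmonic, and $s\log|P_\lambda|+\psi=(1-\eta)\log|P_\varpi|$. By Lemma \ref{lem:BS} and Theorem \ref{thm:DK}, the integral $\int_B|Q|^{-2s}e^{-2\psi}$ is bounded for $Q$ in a neighborhood of $P_\lambda$ in the space of polynomials of degree at most $2M|\lambda|$.

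Suppose $A\ne0$. Put $R=C_1/|A|\ge1$ and
\[
Q(u)=A^{-1}R^{-2M|\lambda|}P(R\cdot u).
\]
The coefficients of $Q-P_\lambda$ are $O(1/C_1)$, so $Q$ lies in this neighborhood if the constant $C_1$ is large. Now $\psi$ is bounded above on $B$, and $B\subset R\cdot B$. A change of variables gives
\[
\int_B|P|^{-2s}\le C\int_{R\cdot B}|P|^{-2s}e^{-2\psi}
=C|A|^{-2s}R^{2\eta\Lambda}\int_B|Q|^{-2s}e^{-2\psi}\le C'|A|^{-2s'}.
\]
By \eqref{eq:push}, we conclude that
\begin{equation}\label{eq:local}
\int_{hOh'}|F|^{-2s}\le C|\widehat F(h,h')|^{-2s'}.
\end{equation}

\emph{Step 3: covering.} Every point of $G$ has a neighborhood that is contained in $hOh'$ for all $(h,h')$ in some non-empty, relatively compact open set $\mathcal N\subset G\times G$. A regular function that vanishes on $\mathcal N$ is zero, so $\sup_{\mathcal N}|\widehat F|\ge c\|\widehat F\|$. Apply \eqref{eq:local} at a point of $\mathcal N$ where $|\widehat F|$ is at least half its supremum. Finitely many such neighborhoods cover $\Omega$.
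\end{proof}

\subsection{Two estimates on the torus}

\begin{lem}\label{lem:torus}
Let $a\ne0$ be an integer and $0<s<1/|a|$. Then $|D(t)|^2|D(t^a)|^{-2s}$ is locally integrable on $T$.
\end{lem}

\begin{proof}
Fix $t_0\in T$. Let $\Phi'=\{\alpha:\alpha(t_0)^a=1\}$ and $\Phi''=\{\alpha:\alpha(t_0)=1\}$. In exponential coordinates at $t_0$, the function is comparable to
\[
\prod_{\alpha\in\Phi''}|\alpha|^2\prod_{\alpha\in\Phi'}|\alpha|^{-2s}.
\]
Blowing up the flats of this hyperplane arrangement gives a log resolution \cite{DP}. So it suffices to show that
\begin{equation}\label{eq:flat}
\rk\Sigma+|\Sigma\cap\Phi''|\ge|\Sigma|/|a|
\end{equation}
whenever $\Sigma$ is the set of roots in $\Phi'$ that vanish on a given flat.

Such a $\Sigma$ is the root system of a semisimple subalgebra. On it, $t_0$ induces an inner automorphism of order dividing $a$, and the left side of \eqref{eq:flat} is the dimension of the fixed subalgebra. Reeder \cite[Theorem 1]{Ree} proved that an inner automorphism of order $e$ of a simple Lie algebra with $N$ roots has a fixed subalgebra of dimension at least $N/e$. Summing over the simple ideals gives \eqref{eq:flat}.

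For $\SU_n$ only the ideals $\mathfrak{sl}_k$ occur, and there the inequality is elementary. The fixed subalgebra has dimension at least $\max(k-1,k^2/e-1)\ge k(k-1)/e$.
\end{proof}

\begin{lem}\label{lem:mirror}
For $t\in T$ define $q_t\in\C[G]$ by $q_t(h)=\Delta_\varpi(hth^{-1}\omega)$. If $0<\sigma<1$ and $t$ ranges over a compact set, then $\|q_t\|\ge c|D(t)|^{1/(2\sigma)}$.
\end{lem}

\begin{proof}
We may assume that $t$ is regular. Then $u\mapsto u'=utu^{-1}t^{-1}$ is a bijection of $U$, with constant complex Jacobian $\prod_{\alpha>0}(1-\alpha(t))$. It maps a fixed ball $B$ onto a set $B_t$ whose volume is comparable to $|D(t)|$, and the sets $B_t$ are uniformly bounded. For $u\in B$, the number $|q_t(u)|$ is comparable to $|\Delta_\varpi(u'\omega)|$. Hence, by Lemma \ref{lem:BS},
\[
|D(t)|\,\|q_t\|^{-2\sigma}\le C\int_{B_t}|\Delta_\varpi(u'\omega)|^{-2\sigma}\,du'\le C'.\qedhere
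\]
\end{proof}

\subsection{Words with at least two letters}

\begin{prop}\label{prop:two}
Suppose that $w$ is not a power of a single letter. Let $f\in\C[G]$ be a class function of leading weight $2\varpi$ that is real on $K$. Then $\E|f(\sW)|^{-s}<\infty$ for all $0<s<1/\ell$.
\end{prop}

\begin{proof}
Let $x$ be a letter that occurs most often in $w$, counting both signs. Let $Y$ be the set of the other letters that occur. Each $y\in Y$ occurs $\ell_y\le\ell/2$ times. After a cyclic permutation,
\[
w=b_1x^{a_1}\cdots b_kx^{a_k},\qquad b_i\in Y^{\pm1}.
\]
Indices are taken modulo $k$. Let $J=\{i:b_{i+1}=b_i^{-1}\}$. Since $w$ is cyclically reduced, $a_i\ne0$ for $i\in J$.

For $t\in T$, let $F_t$ be the function on the semisimple group $G^Y$ obtained from $f\circ w$ by putting $x=t$. Then $F_t\in\cF_\lambda$, where $\lambda=(2\ell_y\varpi)_{y\in Y}$. We have $2\ell_ys<1$, so Proposition \ref{prop:monic} applies to $G^Y$ and $\lambda$.

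To compute $\widehat F_t$, substitute $y=h_y\xi(R)h'_y$. Then $y^{-1}=(h'_y)^{-1}\omega\,\xi(R)\,\omega^{-1}h_y^{-1}$. So each $b\in Y^{\pm1}$ becomes $L_b\,\xi(R)\,L'_b$, with $L_b,L'_b$ independent of $R$. The characters in $f$ other than $\chi_{2\varpi}$ do not contribute to the limit. By \eqref{eq:limit},
\[
\widehat F_t=c\prod_{i=1}^k\Delta_\varpi\bigl(L'_{b_i}t^{a_i}L_{b_{i+1}}\bigr)^2,\qquad c\ne0.
\]
Let $t$ range over a compact subset of $T$. If $i\notin J$, then $L'_{b_i}$ and $L_{b_{i+1}}$ involve different variables. The $i$-th factor is then a non-zero function for every $t$, and its norm is bounded below. If $i\in J$, then the $i$-th factor is a non-zero constant times $q_{t^{a_i}}(L'_{b_i})^2$.

The coordinate ring of $G^Y\times G^Y$ is a domain. By compactness of unit spheres, the norm of a product of functions from fixed finite dimensional subspaces is at least a constant times the product of their norms. Lemma \ref{lem:mirror} therefore gives
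\[
\|\widehat F_t\|\ge c\prod_{i\in J}|D(t^{a_i})|^{1/\sigma}.
\]
Choose $s'>s$ and $\sigma<1$ with $e:=s'/\sigma<1/\ell$. By Proposition \ref{prop:monic}, for compact $\Omega\subset G^Y$,
\[
\int_\Omega|F_t|^{-2s}\le C\prod_{i\in J}|D(t^{a_i})|^{-2e}.
\]
Put $a=\sum_{i\in J}|a_i|\le\ell$. Apply H\"older's inequality with exponents $a/|a_i|$ to the measure $|D(t)|^2\,dt$. Since $ea/|a_i|<1/|a_i|$, Lemma \ref{lem:torus} shows that $|D(t)|^2|F_t(y)|^{-2s}$ is locally integrable on $T\times G^Y$.

By Lemma \ref{lem:real}, the function $D(t)|F_t(y)|^{-s}$ is integrable on $(T\cap K)\times K^Y$. By the Weyl integration formula in the variable $x$, its integral is a constant times $\E|f(\sW)|^{-s}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disc}(1)]
If $w=x^{\pm\ell}$, use the Weyl integration formula with Lemmas \ref{lem:torus} and \ref{lem:real}. Otherwise apply Proposition \ref{prop:two} to $f=D$.
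\end{proof}

The discriminant of $\SU_n$ vanishes to order $n^2-n$ at the identity. Another function of the same leading weight vanishes to higher order.

\begin{lem}\label{lem:order}
There is a class function $f\in\C[\mathrm{SL}_n]$ of leading weight $2\varpi$ that is real on $\SU_n$ and vanishes to order at least $n^2-1$ at the identity.
\end{lem}

\begin{proof}
Put $\chi_j(g)=\tr\Lambda^jg$ for $0\le j\le n$. The function $e_i(g)=\tr\Lambda^i(g-1)$ vanishes to order at least $i$ at the identity, and
\[
\binom nj^{-1}\chi_j=\sum_{i=0}^n\frac{j(j-1)\cdots(j-i+1)}{n(n-1)\cdots(n-i+1)}\,e_i.
\]
The coefficient of $e_i$ is a polynomial of degree $i$ in $j$. For $1\le k\le n/2$, let $S_k=\{0,\dots,k\}\cup\{n-k+1,\dots,n\}$, and put
\[
f_k=\sum_{j\in S_k}\frac{\binom nj^{-1}\chi_j}{\prod_{j'\in S_k\setminus\{j\}}(j-j')}.
\]
A divided difference on $2k+1$ points kills polynomials of degree less than $2k$. So $f_k$ vanishes to order at least $2k$. Since $|\varpi_j|=j(n-j)$, the leading weight of $f_k$ is $\varpi_k$. For $k>n/2$ put $f_k=f_{n-k}$, and define
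\[
f(g)=\prod_{k=1}^{n-1}f_k(g)f_k(g^{-1}).
\]
This is non-negative on $\SU_n$ and has leading weight $\sum_k(\varpi_k+\varpi_{n-k})=2\varpi$. Its order of vanishing is at least $4\sum_k\min(k,n-k)=4\lfloor n^2/4\rfloor\ge n^2-1$.
\end{proof}

\section{Small ball estimates, Fourier coefficients and densities}

\subsection{Small ball estimates}

Write $\tau=\tau_{w,\SU_n}$ and $\mu=\mu_{\SU_n}$. We first compare balls with their saturations under conjugation.

\begin{lem}\label{lem:classes}
Let $g\in\SU_n$ and $0<\delta<1/3$. Let $\cO$ be the union of the conjugates of $B(g,\delta)$. With an absolute constant $C$:
\begin{enumerate}
\item $D_\delta(h)\le C^{n^2}D_\delta(g)$ for all $h\in\cO$;
\item $\tau(B(g,\delta))\le C^{n^2}\delta^{n^2}D_\delta(g)^{-1}\,\tau(\cO)$.
\end{enumerate}
\end{lem}

\begin{proof}
By the Hoffman--Wielandt inequality, the eigenvalues of $h$ can be ordered so that the numbers $e_i=|h_i-g_i|$ satisfy $\sum e_i\le\pi n\delta$. Then
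\[
D_\delta(h)/D_\delta(g)\le\prod_{i,j}\bigl(1+(e_i+e_j)/\delta\bigr)\le e^{2\pi n^2}.
\]
This proves (1).

For (2), let $k$ be Haar random, and put $p=\Prob(kgk^{-1}\in B(g,2\delta))$. For $h\in B(g,\delta)$, and hence for all $h\in\cO$, the triangle inequality gives
\[
\Prob(khk^{-1}\in B(g,\delta))\le p\le\Prob(khk^{-1}\in B(g,3\delta)).
\]
Integrate the first inequality against $\tau$ and the second against $\mu$. We get
\begin{equation}\label{eq:ratio}
\tau(B(g,\delta))\le p\,\tau(\cO)\le\frac{\mu(B(g,3\delta))}{\mu(\cO)}\,\tau(\cO).
\end{equation}

To bound $\mu(\cO)$ from below, assume that $g$ is diagonal. Let $\phi_1,\dots,\phi_n$ be independent and uniform on $[-\delta/2,\delta/2]$, with average $\bar\phi$. Put $t=g\operatorname{diag}(e^{i(\phi_j-\bar\phi)})\in B(g,\delta)$. The law of $t$ has density at most $n(2\pi/\delta)^{n-1}$ on the diagonal torus. For $i\ne j$ we have $\E\log|t_i-t_j|\ge\log(\delta+|g_i-g_j|)-C$. By Jensen's inequality and \eqref{eq:factor},
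\[
\E D(t)\ge C^{-n^2}\delta^{-n}D_\delta(g).
\]
The Weyl integration formula now gives $\mu(\cO)\ge C^{-n^2}\delta^{-1}D_\delta(g)$. Insert this and \eqref{eq:vol} in \eqref{eq:ratio}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ball}]
By Lemma \ref{lem:classes}(1), Markov's inequality and Theorem \ref{thm:disc}(2),
\[
\tau(\cO)\le C^{n^2}\delta^{-3n}D_\delta(g)^{1/\ell}.
\]
Since $D_\delta(g)\ge\delta^{n^2}$, Lemma \ref{lem:classes}(2) gives
\[
\tau(B(g,\delta))\le C^{n^2}\delta^{n^2-3n}D_\delta(g)^{1/\ell-1}\le C^{n^2}\delta^{n^2/\ell-3n}.
\]
This is part (2).

Suppose $n\ge6\ell(\ell+1)$. Then $n^2/\ell-3n\ge n^2/(\ell+1)+n^2/(2\ell(\ell+1))$. By \eqref{eq:vol}, part (1) follows, without the constant $C_\ell$, for $\delta<C^{-2\ell(\ell+1)}$.

Finitely many $n$ remain, so constants may now depend on $n$ and $w$. It suffices to prove
\begin{equation}\label{eq:goal}
\tau(B(g,\delta))\le C\delta^d
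\end{equation}
uniformly in $g$, for some $d>(n^2-1)/(\ell+1)$. In the exceptional case $n=\ell$, $w=x_i^{\pm\ell}$, we need only $d=(n^2-1)/(\ell+1)$.

\emph{The case $n>\ell$.} On $\cO$ we have $D\le C\delta^{-n}D_\delta(g)$. So Theorem \ref{thm:disc}(1) gives $\tau(\cO)\le C(\delta^{-n}D_\delta(g))^s$ for every $0<s<1/\ell$. As above, Lemma \ref{lem:classes}(2) yields \eqref{eq:goal} with $d=s(n^2-n)$. This suffices, because $(n^2-n)/\ell>(n^2-1)/(\ell+1)$ when $n>\ell$.

\emph{The case $n\le\ell$.} First let $g=z$ be central. If $w=x^{\pm\ell}$, the Weyl integration formula gives \eqref{eq:goal} with $d=n-1$. This is at least $(n^2-1)/(\ell+1)$, with equality only for $n=\ell$. For other words, take $f$ from Lemma \ref{lem:order}. The function $h\mapsto f(z^{-1}h)$ has leading weight $2\varpi$ and is $O(\delta^{n^2-1})$ on $B(z,\delta)$. Proposition \ref{prop:two} then gives \eqref{eq:goal} at $z$ with any $d<(n^2-1)/\ell$. In both cases $d\le2(n-1)$.

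For general $g$, put $\epsilon=\max(\delta,\osc(g))$. The set $\cO$ lies within $C\epsilon$ of the center, so $\tau(\cO)\le C\epsilon^d$. If $\epsilon>\delta$, two eigenvalues of $g$ are at distance at least $c\epsilon$. Every other eigenvalue is at distance at least $c\epsilon/2$ from one of them. So at least $2(n-1)$ factors of $D_\delta(g)$ are bounded below by a constant times $\epsilon$. The same is trivially true if $\epsilon=\delta$. Lemma \ref{lem:classes}(2) gives
\[
\tau(B(g,\delta))\le C(\delta/\epsilon)^{2(n-1)}\epsilon^d\le C\delta^d.\qedhere
\]
\end{proof}

\subsection{Fourier coefficients and densities}

Put $a_\rho=\E\rho(\sW)$. The Fourier series of $\tau_{w,K}^{*t}$ is $\sum_\rho\bar a_\rho^{\,t}\rho(1)^{1-t}\rho$. For $K$ simple with Coxeter number $h$, the series $\sum_\rho\rho(1)^{-u}$ converges for $u>2/h$ by \cite[Theorem 5.1]{LL}. Hence $\tau_{w,K}^{*t}$ has a continuous density as soon as
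\begin{equation}\label{eq:criterion}
|a_\rho|\le C\rho(1)^{1-\theta}\ \text{ for all }\rho,\qquad\text{with }t\theta>2+2/h.
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:general}]
The Weyl character formula gives $|\rho(g)|\le C_KD(g)^{-1/2}$. Together with $|\rho(g)|\le\rho(1)$, this yields $|\rho(g)|\le C_K\rho(1)^{1-\theta}D(g)^{-\theta/2}$ for $0<\theta\le1$. Now apply Theorem \ref{thm:disc}(1) and \eqref{eq:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fourier}]
Extend $\rho$ to $\U_n$ and apply Lemma \ref{lem:uniform} with $\kappa=n^{-1/3}$. Interpolating with $|\rho(g)|\le\rho(1)$, we get
\[
|\rho(g)|\le n^{Cn^2}\rho(1)^{1-2/\ell+2\kappa}D_\delta(g)^{-1/\ell}.
\]
Here $\delta^{-3n}=8^n\rho(1)^{6\kappa}$. So Theorem \ref{thm:disc}(2) gives, with an absolute constant $C$,
\[
\E|\rho(\sW)|\le n^{Cn^2}\rho(1)^{1-2/\ell+8n^{-1/3}}.
\]
This proves the theorem when $8n^{-1/3}\le(2/\ell-\theta)/2$. For the finitely many other $n$, use Corollary \ref{cor:general} with an exponent strictly between $\theta$ and $2/\ell$.
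\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:density}]
The Coxeter number of $\SU_n$ is $n$. Corollary \ref{cor:general} covers $t\ge\ell+1$ when $n>\ell$, and $t\ge\ell+2$ when $2n>\ell$. Suppose that $2n\le\ell$, and choose $\theta$ with
\[
\frac{2(n+1)}{n(\ell+2)}<\theta<\frac{2(n+1)}{n(\ell+1)}.
\]
Then $\theta\le1/(n-1)$ and $\theta n(n-1)/2<(n^2-1)/(\ell+1)$. Theorem \ref{thm:ball}(1), applied at the central elements, shows that $\E\osc(\sW)^{-\theta n(n-1)/2}<\infty$. By Lemma \ref{lem:center}, $|a_\rho|\le C\rho(1)^{1-\theta}$. Since $(\ell+2)\theta>2+2/n$, criterion \eqref{eq:criterion} applies.
\end{proof}

\section{Optimality: the power word}

The following sharpens \cite[Proposition 7.5]{AGL}.

\begin{prop}\label{prop:optimal}
Let $w=x^\ell$ and $\tau=\tau_{w,\SU_n}$, where $\ell$ divides $n$.
\begin{enumerate}
\item There are a central element $z$ and $c>0$ with $\tau(B(z,\delta))\ge c\delta^{n^2/\ell-1}$ for all small $\delta$. Hence \eqref{eq:AGL} fails for $\epsilon=1/\ell$, and for $n=\ell$ it fails for every $\epsilon>1/(\ell+1)$. Moreover, $\tau^{*\ell}$ has unbounded density.
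\item If $n=\ell$, there are characters $\rho$ of arbitrarily large degree with $a_\rho\ge c\rho(1)^{1-2/\ell}$. Moreover, $\tau^{*(\ell+1)}$ has unbounded density.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Take $x_0\in\SU_n$ whose eigenvalues are a common scalar times the $\ell$-th roots of unity, each with multiplicity $n/\ell$. Then $z=x_0^\ell$ is central, and the conjugacy class of $x_0$ has codimension $n^2/\ell-1$. The $\delta/\ell$-neighborhood of this class is mapped into $B(z,\delta)$, which gives the lower bound. The claims about \eqref{eq:AGL} follow from \eqref{eq:vol}. Also $\tau^{*\ell}(B(z^\ell,\ell\delta))\ge c^\ell\delta^{n^2-\ell}$, and $n^2-\ell<n^2-1$.

(2) By Rains \cite{Rai}, the eigenvalues of the $n$-th power of a Haar random element of $\U_n$ are independent and uniform. So if $\rho$ is trivial on the center, then $a_\rho$ is the multiplicity of the zero weight in $\rho$. This is non-negative, and it is the largest weight multiplicity of $\rho$.

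Let $N$ be large. Consider highest weights $\sum\lambda_i\varpi_i$ in the root lattice with $N\le\lambda_i<2N$. There are at least $cN^{n-1}$ of them. Each such $\rho$ has degree comparable to $N^{n(n-1)/2}$ and has $O(N^{n-1})$ distinct weights. Hence $a_\rho/\rho(1)\ge cN^{-(n-1)}$, which is the first claim.

Suppose that $\tau^{*(n+1)}$ had bounded density. Then so would its image in $\mathrm{PU}_n$, whose Fourier coefficients are non-negative. Pairing with the heat kernel, as time tends to $0$, gives
\[
\sum_{\rho\in\Irr(\mathrm{PU}_n)}\rho(1)^2\bigl(a_\rho/\rho(1)\bigr)^{n+1}<\infty.
\]
But for every large power of two $N$, the characters above contribute at least
\[
cN^{n-1}N^{n(n-1)}N^{-(n-1)(n+1)}=c
\]
to this sum, a contradiction.
\end{proof}

\end{document}
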